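\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\fh}{\mathfrak{h}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Isomorphism problem for Cherednik algebras]
{Isomorphism and Morita equivalence problems for rational Cherednik algebras}
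\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for the rational Cherednik algebras of all
complex reflection groups and for their spherical subalgebras, and we classify
the Cherednik algebras with regular parameters up to Morita equivalence.
\end{abstract}

\maketitle

\section*{Introduction}

This paper carries a method from the noncommutative cancellation problem over to
representation theory. Lezama-Wang-Zhang \cite[Proposition 4.10]{LWZ} proved
cancellation for certain prime algebras from the fact that an isomorphism must
respect the non-Azumaya locus, and Lu-Wu-Zhang \cite{LuWZ} applied this idea to
Morita equivalences. We apply it to the rational Cherednik algebras of
Etingof-Ginzburg \cite{EG}.

Throughout, $W\subseteq GL(\fh)$ is a finite complex reflection group and
$V=\fh\oplus\fh^*$ is the associated symplectic representation. A
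\emph{parameter} is a conjugation invariant complex function $c$ on the set of
reflections. We write $H_c(W)$ for the rational Cherednik algebra (with $t=1$)
and $U_c(W)$ for its spherical subalgebra [Definition \ref{def1.1}]. Primes refer
to a second set of such data. All isomorphisms and equivalences are linear over
the base field.

\begin{question}\label{que0.1}
When are $H_c(W)$ and $H_{c'}(W')$ isomorphic, and when are they Morita
equivalent? When are $U_c(W)$ and $U_{c'}(W')$ isomorphic?
\end{question}

In rank one this question goes back to Dixmier \cite{Di}, Hodges \cite{Ho} and
Bavula-Jordan \cite{BJ}. Berest-Etingof-Ginzburg conjectured that, for a Coxeter
group and regular parameters, the Morita class determines $c$ up to signs and
integer shifts \cite[Section 8]{BEG1}. In \cite{BEG2} they answered Question
\ref{que0.1} for symmetric groups and transcendental $c$. More recently,
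Tikaradze \cite{Ti} used reduction modulo large primes to solve the Morita problem
for symplectic reflection algebras of products of finite subgroups of
$SL_2(\CC)$, and to obtain further cases in type $A$. We know of no earlier answer
covering all parameters for an irreducible group of rank at least two.

Our first goal is to settle both isomorphism problems without restriction on the
groups or the parameters. Call a group isomorphism $\theta:W\to W'$
\emph{symplectic} if $\theta(w)=gwg^{-1}$ for a linear symplectic isomorphism
$g:V\to V'$. In that case $c'\circ\theta$ is a parameter for $W$.

\begin{theorem}\label{thm0.2}
The algebras $H_c(W)$ and $H_{c'}(W')$ are isomorphic if and only if there are a
symplectic isomorphism $\theta:W\to W'$ and a character $\eta:W\to\CC^\times$ such
that $c'(\theta(s))=\eta(s)c(s)$ for every reflection $s$.
\end{theorem}

\begin{theorem}\label{thm0.3}
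The algebras $U_c(W)$ and $U_{c'}(W')$ are isomorphic if and only if there is a
symplectic isomorphism $\theta:W\to W'$ such that $c'\circ\theta$ is spherically
equivalent to $c$ {\rm [Definition \ref{def1.2}]}.
\end{theorem}

Our second goal concerns Morita equivalence.

\begin{theorem}\label{thm0.4}
If $H_c(W)$ and $H_{c'}(W')$ are Morita equivalent, then there is a symplectic
isomorphism $\theta:W\to W'$ such that $c'\circ\theta$ is Hecke equivalent to $c$
{\rm [Definition \ref{def1.2}]}. The converse holds when $c$ is regular.
\end{theorem}

For non-regular parameters we obtain only the necessary condition. For Coxeter
groups the three theorems take the following form.

\begin{corollary}\label{cor0.5}
Let $W$ be a finite Coxeter group. Below, $\theta$ denotes an automorphism of $W$
preserving the character of $\fh$, and the conditions are imposed for every
reflection $s$.
\begin{enumerate}
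\item $H_c(W)\cong H_{c'}(W)$ if and only if $c'(\theta(s))\in\{c(s),-c(s)\}$ for
some $\theta$.
\item $U_c(W)\cong U_{c'}(W)$ if and only if $c'(\theta(s))\in\{c(s),-1-c(s)\}$ for
some $\theta$.
\item If $H_c(W)$ and $H_{c'}(W)$ are Morita equivalent, then
$c'(\theta(s))\in\pm c(s)+\ZZ$ for some $\theta$. The converse holds when $c$ is
regular.
\end{enumerate}
\end{corollary}

Part (3) proves the conjecture of Berest-Etingof-Ginzburg. The automorphism
$\theta$ cannot be omitted [Example \ref{ex5.2}].

A Cherednik algebra has trivial center, so the method of \cite{LWZ} does not apply
to it directly. We specialize all constants into a prime field $\FF_p$. The
algebra then becomes a finite module over a center which does not depend on $c$
and which determines $W$. The parameter survives in the dimensions of the simple
modules along the non-Azumaya locus. The information travels as follows.
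$$\begin{CD}
\text{equivalence over $\CC$} @>{\text{Lemma \ref{lem4.1}}}>>
\text{equivalence modulo $p$}\\
@. @VV{\text{Section \ref{sec2}}}V\\
\text{parameter modulo $p$} @<{\text{Section \ref{sec3}}}<<
\text{center and non-Azumaya locus}
\end{CD}$$

Several tools are borrowed. Reduction modulo $p$ was brought to this problem by
Tikaradze, and $K_0$ by Hodges and Berest-Etingof-Ginzburg. Centers and Azumaya
loci of Cherednik algebras in characteristic $p$ were studied in \cite{BFG,BrC}.
Lemma \ref{lem3.2} is a version of the completion theorem of
Bezrukavnikov-Etingof \cite{BE}. The isomorphisms and equivalences in the ``if''
directions are known, see \cite{BEG1,BC}; we include short proofs to fix
conventions. The new results are the ``only if'' directions.

Section \ref{sec1} fixes notation. Section \ref{sec2} computes the center, and
Section \ref{sec3} describes the algebra along the non-Azumaya locus. The theorems
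above are proved in Section \ref{sec4}. Section \ref{sec5} collects examples and
open questions.

\section{Definitions and Preliminaries}\label{sec1}

Let $\omega$ be the symplectic form on $V$ for which $\fh$ and $\fh^*$ are
isotropic and $\omega(y,x)=x(y)$ for $y\in\fh$, $x\in\fh^*$. For a reflection $s$,
let $\omega_s$ be the form that equals $\omega$ on $(1-s)V$ and has radical $V^s$.

\begin{definition}\cite{EG}\label{def1.1}
The algebra $H_c(W)$ is the quotient of $TV\rtimes W$ by the relations
$$[v,v']=\omega(v,v')-2\sum_s c(s)\,\omega_s(v,v')\,s,\qquad v,v'\in V,$$
where $s$ runs over the reflections. With $e=|W|^{-1}\sum_{w\in W}w$, we put
$U_c(W)=eH_c(W)e$.
\end{definition}

The ordered monomials $x^\alpha y^\beta w$ form a basis of $H_c(W)$
\cite[Theorem 1.3]{EG}. A symplectic isomorphism $\theta$ induces
$H_{c'\circ\theta}(W)\cong H_{c'}(W')$, and likewise for the spherical subalgebras.
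For a character $\eta$ of $W$, rescaling each $w$ by $\eta(w)$ gives
$H_{\eta c}(W)\cong H_c(W)$.

Let $L\subset\fh$ be a reflecting hyperplane. Its pointwise stabilizer $W_L$ is
cyclic of order $m=m_L$. Choose $\alpha_L\in\fh^*$ with kernel $L$, and let
$\chi=\chi_L$ be the character by which $W_L$ acts on $\alpha_L$. Let
$e_j=e_{L,j}\in\CC W_L$ be the idempotent of $\chi^j$. Define numbers
$\mu_j=\mu_{L,j}$, for $j\in\ZZ$, by
$$\mu_0=0,\qquad \mu_{j+1}-\mu_j=1-2\sum_{1\neq s\in W_L}c(s)\chi^j(s).$$
Then $\mu_{j+m}=\mu_j+m$. Conversely, if one sequence with this property is given
for each $W$-orbit of hyperplanes, then these sequences come, up to additive
constants, from a unique parameter.

\begin{definition}\label{def1.2}
Let $c$ and $c'$ be parameters for the same group $W$.
\begin{enumerate}
\item They are \emph{spherically equivalent} if, for each $L$, the multisets
$\{\mu_1,\dots,\mu_m\}$ and $\{\mu'_1,\dots,\mu'_m\}$ differ by a translation.
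\item They are \emph{Hecke equivalent} if, for each $L$, the multisets
$\{\exp(2\pi i\mu_j/m)\}_{j=1}^m$ and $\{\exp(2\pi i\mu'_j/m)\}_{j=1}^m$ differ by a
scalar factor.
\item We call $c$ \emph{regular} if $H_{c'}(W)$ is simple for every $c'$ Hecke
equivalent to $c$.
\item An \emph{affine permutation} is a bijection $\pi:\ZZ\to\ZZ$ with
$\pi(j+m)=\pi(j)+m$. It \emph{relates $c$ to $c'$ at $L$} if
$\mu'_{\pi(j)}-\mu_j$ does not depend on $j$.
\end{enumerate}
\end{definition}

Hecke equivalent parameters have isomorphic Hecke algebras, and $H_c(W)$ is simple
when its Hecke algebra is semisimple \cite{BEG1,BC}. So the parameters that are
regular in the usual sense are regular in our sense.

\begin{lemma}\label{lem1.3}
Let $c$ and $c'$ be parameters for $W$.
\begin{enumerate}
\item $c'=\eta c$ for a character $\eta$ if and only if, at every $L$, they are
related by a translation $j\mapsto j+a$.
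\item They are spherically equivalent if and only if, at every $L$, they are
related by an affine permutation preserving $\{1,\dots,m\}$.
\item They are Hecke equivalent if and only if, at every $L$, they are related by
some affine permutation.
\item If $W_L=\{1,s\}$, then these three conditions at $L$ read $c'(s)=\pm c(s)$,
$c'(s)\in\{c(s),-1-c(s)\}$ and $c'(s)\in\pm c(s)+\ZZ$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\eta|_{W_L}=\chi^a$, then passing from $c$ to $\eta c$ shifts the sequence of
differences $\mu_{j+1}-\mu_j$ by $a$ places. The restrictions of a character of $W$
to the groups $W_L$ can be prescribed freely, one for each orbit of hyperplanes
\cite{St}. This gives (1). Parts (2) and (3) follow from $\mu_{j+m}=\mu_j+m$. In (4)
we have $\mu_1-\mu_0=1-2c(s)$ and $\mu_2-\mu_1=1+2c(s)$.
\end{proof}

Next we pass to positive characteristic. For each $L$ let $v_L$ be the eigenvector
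of $W_L$ with $\alpha_L(v_L)=1$. Fix a basis of $\fh$. Let $R\subset\CC$ be a
finitely generated ring containing $|W|^{-1}$, the $|W|$th roots of unity, the
values of $c$, and the coordinates of all $w$, $\alpha_L$ and $v_L$. The
$R$-span $H_R$ of the ordered monomials is an $R$-form of $H_c(W)$.

\begin{definition}\label{def1.4}
A \emph{reduction} of $H_c(W)$ is an algebra $H_R\otimes_R\Bbbk$, where
$\Bbbk=\overline{\FF}_p$ and the map $R\to\Bbbk$ has image $\FF_p$. When two
Cherednik algebras are compared, one ring $R$ and one map are used for both.
\end{definition}

Every $R$ admits such a map. Indeed, by the Nullstellensatz $R$ maps to a ring
$\cO_F[1/N]$ with $F$ a number field, and infinitely many primes split completely
in $F$. For any reduction, $p$ does not divide $|W|$. Hence the representations of
subgroups of $W$, the dimensions of their fixed spaces and the arrangement of
hyperplanes are the same over $\Bbbk$ as over $\CC$. Moreover $p\equiv1\pmod{m_L}$,
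and all $\mu_{L,j}$ lie in $\FF_p$.

In the rest of this section $A$ is either $H_c(W)$, with $K=\CC$, or a reduction,
with $K=\Bbbk$. Let $\fh_\reg$ be the complement of the hyperplanes, let
$D(\fh_\reg)$ be its ring of (crystalline) differential operators over $K$, and put
$\cD=D(\fh_\reg)\rtimes W$. Set
$$a_L=\sum_{j=0}^{m-1}(\mu_{L,j}-j)e_{L,j},\qquad
D_y=\partial_y+\sum_L\frac{\alpha_L(y)}{\alpha_L}a_L,\qquad
D^L_y=\partial_y+\frac{\alpha_L(y)}{\alpha_L}a_L .$$
The Dunkl operators $D_y$ satisfy the defining relations of $A$ \cite{DO,EG}. This
is an identity over $R$, so it also holds over $\Bbbk$. By their symbols, the
monomials $D^\beta w$ in the Dunkl operators form a basis of $\cD$ as a left
$K[\fh_\reg]$-module. So $y\mapsto D_y$ identifies $A$ with their $K[\fh]$-span.

Let $A^L\subset\cD$ be the subalgebra generated by $K[\fh]$, $W_L$ and the $D_y^L$.
Choose coordinates $x=\alpha_L,t_2,\dots,t_n$ on $\fh$ with $t_i(v_L)=0$. Then
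$A^L=B\otimes D(L)$, where $D(L)$ is the Weyl algebra in the $t_i$, and $B$ is
generated by $x$, $W_L$ and $D=\partial_x+x^{-1}a_L$. The operator
$E=x\partial_x=xD-a_L$ lies in $B$. Let $\cO_L$ be the local ring of $\fh$ at the
generic point of $L$. The products below are formed in $K(\fh)\otimes_{K[\fh]}\cD$.

\begin{lemma}\label{lem1.5}
The following hold.
\begin{enumerate}
\item For $l\geq0$ and $j\in\ZZ$,
\begin{equation}\label{E1.5.1}\tag{E1.5.1}
x^lD^le_j=\prod_{i=0}^{l-1}(E-j+\mu_{j-i})\,e_j .
\end{equation}
\item $A=\cD\cap\bigcap_L\cO_LA$.
\item $A^L\subseteq\cO_LA$ and $\cO_LAe=\cO_LA^Le$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use induction on $l$, together with $De_j=x^{-1}(E-j+\mu_j)e_j$,
$Ex^{-1}=x^{-1}(E-1)$ and $x^{-1}e_j=e_{j-1}x^{-1}$.

(2) Expand in the basis $D^\beta w$ and use $K[\fh]=K[\fh_\reg]\cap\bigcap_L\cO_L$.

(3) The set $\cO_LA$ is stable under left multiplication by $\cO_L$ and by $W_L$.
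For $f\in\cO_L$ we have $[D_y^L,f]\in\cO_LW_L$. For $a\in A$ we have
$D^L_ya\in\cO_LA$, because $\alpha_{L'}$ is a unit of $\cO_L$ when $L'\neq L$. Hence
$\cO_LA$ is stable under left multiplication by $A^L$, and so it contains $A^L$.
The elements $(D^L)^\beta e$ of $\cO_LAe$ have the same symbols as the elements of
the $\cO_L$-basis $D^\beta e$. So they form a basis too.
\end{proof}

\section{The center controls the group}\label{sec2}

In this section and the next, $A$ is a reduction of $H_c(W)$ and $n=\dim\fh$. Let
$P\subset\cD$ be the polynomial ring generated by the $p$th powers of the
coordinates and of the partial derivatives. Since $W$ acts by matrices over
$\FF_p$, we can identify $\Spec P$ equivariantly with
$V_\Bbbk=\fh_\Bbbk\oplus\fh_\Bbbk^*$.

\begin{proposition}\label{pro2.1}
The center of $A$ is $Z:=P^W$, and the center of $eAe$ is $eZ\cong Z$. Moreover $A$
is a finite $Z$-module.
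\end{proposition}

\begin{proof}
We first show that $P^{W_L}\subseteq A^L$. The ring $P^{W_L}$ is generated by the
center of $D(L)$ and by $x^{mp}$, $x^p\partial_x^p$ and $\partial_x^{mp}$. We have
$x^p\partial_x^p=E^p-E\in B$. As $i$ runs from $0$ to $mp-1$, the element
$\mu_{j-i}-j$ takes each value in $\FF_p$ exactly $m$ times. So \eqref{E1.5.1} gives
$x^{mp}D^{mp}=(E^p-E)^m=x^{mp}\partial_x^{mp}$, whence $\partial_x^{mp}=D^{mp}\in B$.
By Lemma \ref{lem1.5}(2,3), it follows that $P^W\subseteq A$.

The center of $D(\fh_\reg)$ is the localization $P_\reg$ of $P$ at the elements
$\alpha_L^p$. As $W$ acts faithfully on this domain, $Z(\cD)=P_\reg^W$. The ring
$\cD$ is a central localization of $A$, so $Z(A)=A\cap P^W_\reg$. The symbol of an
element of $A$ has polynomial coefficients. Therefore the part of highest order of
an element of $A\cap P^W_\reg$ lies in $P^W$. Subtracting it and using induction
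on the order, we get $Z(A)=P^W$.

Since $W$ acts freely on $\fh_\reg$, we have $\cD e\cD=\cD$ and thus
$Z(e\cD e)=eP_\reg^W$. The same induction gives $Z(eAe)=eP^W$. Finally, the
associated graded ring $\Bbbk[V_\Bbbk]\rtimes W$ of $A$ is finite over that of $P^W$.
\end{proof}

\begin{lemma}\label{lem2.2}
Every isomorphism $V_\Bbbk/W\cong V'_\Bbbk/W'$ lifts to an isomorphism of varieties
$\varphi:V_\Bbbk\to V'_\Bbbk$. It satisfies $\varphi w\varphi^{-1}=\theta(w)$ for a
symplectic isomorphism $\theta:W\to W'$.
\end{lemma}

\begin{proof}
Identify the two quotients. Nontrivial elements of $W$ and $W'$ have fixed spaces
of codimension at least two. So both quotient maps are \'etale over an open set $Y$
whose complement has codimension at least two. Pull the $W'$-cover of $Y$ back to
the preimage $\widetilde Y\subseteq V_\Bbbk$ of $Y$. By purity of the branch locus
it extends to an \'etale $W'$-cover of $V_\Bbbk$. This cover is trivial, since an
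affine space has no nontrivial connected Galois \'etale cover of degree prime to
$p$ \cite[Expos\'es X and XIII]{SGA}. A section gives a morphism
$\widetilde Y\to V'_\Bbbk$ over $Y$, which extends to
$\varphi:V_\Bbbk\to V'_\Bbbk$.

The map $\varphi$ is finite of degree $|W|/|W'|$. By symmetry this degree is one,
so $\varphi$ is an isomorphism. Conjugation by $\varphi$ is an isomorphism $\theta$
of the two Galois groups.

The point $\varphi(0)$ is fixed by $W'$, and the differential of $\varphi$ at $0$
is a $\theta$-equivariant linear isomorphism $V_\Bbbk\to V'_\Bbbk$. As $p\nmid|W|$,
there is also a $\theta$-equivariant linear isomorphism $g:V\to V'$ over $\CC$.
Write $g^*\omega'=\omega(u\,\cdot,\cdot)$, where $u$ is invertible, self-adjoint for
$\omega$, and commutes with $W$. Choose a square root $u^{1/2}$ that is a
polynomial in $u$. Then $gu^{-1/2}$ is symplectic and $\theta$-equivariant.
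\end{proof}

The last paragraph also shows that an isomorphism $W\to W'$ is symplectic as soon
as it matches the characters of $V$ and $V'$.

\section{The non-Azumaya locus and the parameter}\label{sec3}

The non-Azumaya locus of $A$ is the singular locus of $\Spec Z=V_\Bbbk/W$
\cite{BrC}. Its components are the images of the subspaces $V_\Bbbk^{W_L}$. We now
describe $A$ at a general point of one component.

Fix $L$. Call $\tilde z=(b,b^*)\in V_\Bbbk^{W_L}$ \emph{general} if $b$ lies on no
hyperplane other than $L$. The stabilizers of $b$ and $\tilde z$ are then $W_L$.
Let $z\in\Spec Z$ be the image of $\tilde z$, let $\widehat P$ and $\widehat Z$ be
the completions at these points, and put $\widehat A=A\otimes_Z\widehat Z$. Then
$\widehat Z=\widehat P^{W_L}$. The ring $\widehat P$ is a power series ring in
$u=x^p$, $v=\partial_x^p$ and $2n-2$ invariant variables, and $W_L$ acts on $u$ and
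$v$ by $\chi$ and $\chi^{-1}$. Let $\widehat P_\nu$ be its $\chi^\nu$-isotypic part,
so that
$$\widehat P_\nu=u^\nu\widehat Z+v^{m-\nu}\widehat Z\qquad(0\leq\nu\leq m).$$

\begin{lemma}\label{lem3.1}
If $\widehat P_\nu\cong\widehat P_{\nu'}$ as $\widehat Z$-modules, then
$\nu\equiv\nu'\pmod m$.
\end{lemma}

\begin{proof}
An isomorphism is multiplication by an element $f$ of weight $\chi^{\nu'-\nu}$ in
the fraction field of $\widehat P$. Both $fu^\nu$ and $fv^{m-\nu}$ lie in the
factorial ring $\widehat P$, so $f\in\widehat P$. In the same way
$f^{-1}\in\widehat P$. A unit has nonzero constant term, so its weight is trivial.
\end{proof}

Put $\widehat B=B\otimes_{\Bbbk[u,v]^{W_L}}\widehat Z$.

\begin{lemma}\label{lem3.2}
There is a full idempotent $\varepsilon\in\widehat A$, commuting with $W_L$, such that
$\varepsilon\widehat A\varepsilon\cong M_{p^{n-1}}(\widehat B)$ compatibly with
$\widehat Z$ and $W_L$. Every $\widehat A$-module $M$ is isomorphic to
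$\Ind_{W_L}^W\varepsilon M$ as a $W$-module.
\end{lemma}

\begin{proof}
Let $C_0\subset P$ be the subring generated by the $p$th powers of the coordinates
on $\fh$. Let $C=C_0^W$, and let $\widehat C$ be its completion at the image of $b$.
Then $C_0\otimes_C\widehat C$ is the product of the completions of $C_0$ at the
points of $Wb$. Let $\varepsilon$ be the idempotent belonging to $b$, regarded in
$$\widetilde A:=A\otimes_C\widehat C\subseteq\cD\otimes_C\widehat C.$$
It commutes with $D(\fh_\reg)$ and with $W_L$. Its conjugates $w\varepsilon w^{-1}$,
for $w\in W/W_L$, are orthogonal with sum $1$. This gives fullness and the last
assertion.

Put $\widehat\cO=\varepsilon(\Bbbk[\fh]\otimes_C\widehat C)$. For $L'\neq L$, the
element $\varepsilon\alpha_{L'}$ is a unit of $\widehat\cO$, and
$\varepsilon a_{L'}\varepsilon\in\Bbbk\varepsilon$ because $W_{L'}\cap W_L=1$. Hence
$\varepsilon D_y\varepsilon-\varepsilon D_y^L\in\widehat\cO$. So
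$\varepsilon\widetilde A\varepsilon$ contains the algebra generated by $\widehat\cO$
and $\varepsilon A^L$, which is $A^L\otimes_{C_0^{W_L}}\widehat C$. For the order
filtration, both algebras have associated graded ring
$\widehat\cO[y_1,\dots,y_n]\rtimes W_L$. Thus they are equal.

Multiplication by $\varepsilon$ identifies $Z\otimes_C\widehat C$ with
$P^{W_L}\otimes_{C_0^{W_L}}\widehat C$. Completing at $z$ gives
$\varepsilon\widehat A\varepsilon\cong(B\otimes D(L))\otimes_{P^{W_L}}\widehat Z$.
Finally, $D(L)$ is Azumaya of degree $p^{n-1}$ over its center. So it splits over
the complete local ring $\widehat Z$, whose residue field is $\Bbbk$.
\end{proof}

\begin{definition}\label{def3.3}
An integer $i$ is a \emph{cut} (for $A$ at $L$) if $\mu_i=0$ in $\FF_p$. List the
cuts as $\cdots<i_0<i_1<\cdots$. The sets $I_r=\{j\in\ZZ\mid i_r\leq j<i_{r+1}\}$ are
called \emph{arcs}.
\end{definition}

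Since $\mu_{j+m}=\mu_j+m$, each residue class modulo $m$ contains exactly one cut
modulo $mp$. Thus $i_{r+m}=i_r+mp$, and $i_0,\dots,i_{m-1}$ are distinct modulo $m$.

\begin{proposition}\label{pro3.4}
The algebra $\widehat A$ has exactly $m$ simple modules $S_r$, where $r\in\ZZ/m$.
They and their projective covers $\Pi_r$ satisfy the following.
\begin{enumerate}
\item $\Hom_{\widehat A}(\Pi_s,\Pi_r)\cong\widehat P_{s-r}$ as $\widehat Z$-modules.
\item As a $W$-module, $S_r$ is the sum of $p^{n-1}$ copies of
$\bigoplus_{j\in I_r}\Ind_{W_L}^W\chi^j$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem3.2} it suffices to prove the corresponding statements for
$\widehat B$, with $\bigoplus_{j\in I_r}\chi^j$ in part (2). The algebra $B$ is
finite and torsion-free over $\Bbbk[u,v]^{W_L}$. By flatness, $\widehat B$ is a
nonzero torsion-free $\widehat Z$-module. In particular, $x$ is a nonzerodivisor in
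$\widehat B$, since $x^{mp}=u^m$.

The equation $E^p-E=uv$ has $p$ roots in $\widehat Z$, one of the form
$i+(\text{unit})uv$ for each $i\in\FF_p$. Multiply the resulting spectral
idempotents of $E$ by the $e_j$. Since $\ZZ/mp=\ZZ/m\times\FF_p$, we obtain
orthogonal idempotents $f_i$, for $i\in\ZZ/mp$, with sum $1$ and with
$$e_if_i=f_i,\qquad (E-i)f_i\in\widehat Z^\times uv\,f_i,\qquad
xf_i=f_{i+1}x,\qquad Df_i=f_{i-1}D.$$
The third relation shows that if one $f_i$ vanished then all would. So all are
nonzero.

By \eqref{E1.5.1}, $B$ is spanned by the products of $x^l$ or $D^l$ with elements
of $\Bbbk[E]W_L$. Hence $\widehat B$ is spanned over $\widehat Z$ by the $x^lf_i$ and
$D^lf_i$. Let $i\leq j<i+mp$ and $N=mp-(j-i)$. Since $x^{mp}$ and $D^{mp}$ lie in
$\widehat Z$,
$$f_j\widehat Bf_i=\widehat Z\,x^{j-i}f_i+\widehat Z\,D^Nf_i .$$
Multiply on the left by $x^N$. The first generator becomes $u^mf_i$, and the second
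becomes
$$\prod_{l=0}^{N-1}(E-i+\mu_{i-l})f_i .$$
A factor of this product is a unit multiple of $uv$ if $i-l$ is a cut, and is a
unit otherwise. Let $\nu$ be the number of cuts in the interval $(i,j]$. Then
$(i-N,i]$ contains $m-\nu$ cuts. Consequently
\begin{equation}\label{E3.4.1}\tag{E3.4.1}
f_j\widehat Bf_i\cong u^m\widehat Z+(uv)^{m-\nu}\widehat Z
=u^{m-\nu}\widehat P_\nu\cong\widehat P_\nu .
\end{equation}
If $i\in I_r$ and $j\in I_s$, then $\nu=s-r$.

Taking $j=i$ gives $f_i\widehat Bf_i=\widehat Zf_i$, a local ring with residue field
$\Bbbk$. So $\widehat B=\bigoplus_i\widehat Bf_i$ is a decomposition into projective
covers of simple modules. If $i+1$ is not a cut, then $xDf_{i+1}$ is a unit of
$\widehat Zf_{i+1}$. Thus $\widehat Bf_{i+1}$ is a summand of the indecomposable
module $\widehat Bf_i$, and the two are isomorphic. Hence the isomorphism class of
$\widehat Bf_i$ depends only on the arc $I_r$ containing $i$. By \eqref{E3.4.1} and
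Lemma \ref{lem3.1}, arcs whose indices differ modulo $m$ give different classes.

So there are $m$ simple modules, and \eqref{E3.4.1} is part (1). On the $r$th simple
module, $f_j$ has rank one if $j\in I_r$ modulo $mp$, and rank zero otherwise. As
$e_jf_j=f_j$, part (2) follows.
\end{proof}

Part (1) arranges the simple modules on an oriented cycle, and part (2) records
the distances between the cuts. The next result says that an equivalence respects
the cycle.

Let $\theta:W\to W'$ be symplectic. For each $L$ there are a hyperplane $L'$ and a
sign $\sigma=\sigma_L$ with
$$\theta(W_L)=W'_{L'},\qquad \chi_{L'}\circ\theta=\chi_L^\sigma ,$$
because $W_L$ acts on $V$ by $\chi$, $\chi^{-1}$ and trivial characters. (If $m=2$,
take $\sigma=1$.) The sequence $\mu''$ of $c'\circ\theta$ at $L$ is expressed through
the sequence $\mu'$ of $c'$ at $L'$ by
\begin{equation}\label{E3.4.2}\tag{E3.4.2}
\mu''_j=\mu'_j\quad(\sigma=1),\qquad\qquad
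\mu''_j=\mu'_1-\mu'_{1-j}\quad(\sigma=-1).
\end{equation}

\begin{proposition}\label{pro3.5}
Let $A$ and $A'$ be reductions of $H_c(W)$ and $H_{c'}(W')$. Suppose that we are
given either
\begin{enumerate}
\item[(a)] a Morita equivalence between $A$ and $A'$, or
\item[(b)] an isomorphism $eAe\cong e'A'e'$.
\end{enumerate}
Then there is a symplectic isomorphism $\theta:W\to W'$ with the following
property. For each $L$ there are general points for $L$ and $L'$, and an integer
$a$, such that for all $r$ the module $S_r$ corresponds to $S'_{\sigma r+a}$ in case
{\rm(a)}, and $eS_r$ corresponds to $e'S'_{\sigma r+a}$ in case {\rm(b)}.
\end{proposition}

\begin{proof}
In both cases Proposition \ref{pro2.1} yields an isomorphism $Z\cong Z'$ over which
the given equivalence is linear. Let $\varphi$ and $\theta$ be as in Lemma
\ref{lem2.2}. The map $\varphi$ carries $V_\Bbbk^{W_L}$ onto the fixed space of
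$W'_{L'}$. These spaces are irreducible, so we can choose $\tilde z$ such that both
$\tilde z$ and $\varphi(\tilde z)$ are general. Then $\varphi$ identifies
$\widehat Z$ with $\widehat Z'$, and $\widehat P_\nu$ with $\widehat P'_{\sigma\nu}$.

(a) The completed equivalence sends $\Pi_r$ to $\Pi'_{\rho(r)}$ for a permutation
$\rho$ of $\ZZ/m$, and it preserves $\Hom$ groups as $\widehat Z$-modules. By
Proposition \ref{pro3.4}(1) and Lemma \ref{lem3.1}, $\rho(s)-\rho(r)=\sigma(s-r)$.

(b) Let $J$ be the set of $r$ with $eS_r\neq0$. The simple $e\widehat Ae$-modules are
the $eS_r$ with $r\in J$, and their projective covers are the $e\Pi_r$. For
$r,s\in J$, the module $\Pi_s$ is a summand of $\widehat Ae$, so
$\Hom(e\Pi_s,e\Pi_r)=\Hom(\Pi_s,\Pi_r)$. As in (a), the induced bijection $J\to J'$
has the form $r\mapsto\sigma r+a$. For $r\notin J$, both $eS_r$ and
$e'S'_{\sigma r+a}$ are zero.
\end{proof}

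\section{Applications to the isomorphism and Morita problems}\label{sec4}

A Morita equivalence changes the dimensions of modules. The first lemma shows that
it does so by a rule which is independent of $p$.

\begin{lemma}\label{lem4.1}
Suppose that $H_c(W)$ and $H_{c'}(W')$ are Morita equivalent. Then there are a ring
$R$ and a homomorphism $d:K_0(\CC W)\to\ZZ$ with the following property. For every
reduction over $R$, or over a larger ring, there is an equivalence $F$ from
$A$-modules to $A'$-modules such that
$$\dim F(M)=d([M])$$
for all finite dimensional $M$. Here $[M]$ is the class of $M$ as a $W$-module. If
the algebras are isomorphic, we may take $d=\dim$.
\end{lemma}

\begin{proof}
Write $H=H_c(W)$ and $H_{c'}(W')\cong fM_N(H)f$ with $f$ a full idempotent. The
equivalence is given by tensoring with $Q=fH^N$. By Quillen's theorem on filtered
rings \cite[Section 6, Theorem 7]{Qu}, induction $K_0(\CC W)\to K_0(H)$ is an
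isomorphism. So there are finite dimensional right $\CC W$-modules $Q_1,Q_2$ with
\begin{equation}\label{E4.1.1}\tag{E4.1.1}
Q\oplus(Q_1\otimes_{\CC W}H)\cong Q_2\otimes_{\CC W}H .
\end{equation}
Put $d([M])=\dim Q_2\otimes_WM-\dim Q_1\otimes_WM$. For an isomorphism of algebras,
take $Q=H$, $Q_1=0$ and $Q_2=\CC W$.

Choose $R$ so that $f$, a relation $1=\sum a_ifb_i$, idempotent matrices defining
the $Q_i$, and mutually inverse matrices defining \eqref{E4.1.1} are all defined
over $R$. The $R$-algebra $fM_N(H_R)f$ is finitely generated, as one sees by
inserting $1=\sum a_ifb_i$ between the letters of a word in the generators of
$M_N(H_R)$. After enlarging $R$, the given isomorphism and its inverse therefore
restrict to $H'_R\cong fM_N(H_R)f$. All of these data specialize to $\Bbbk$, and
\eqref{E4.1.1} gives the formula.
\end{proof}

\begin{theorem}\label{thm4.2}
In the situation of Lemma \ref{lem4.1}, put
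$$d_{L,j}=\frac{m_L}{|W|}\,d\big(\Ind_{W_L}^W\chi_L^j\big).$$
Then there is a symplectic isomorphism $\theta:W\to W'$ such that, at every $L$, the
parameter $c$ is related to $c'\circ\theta$ by an affine permutation $\pi_L$ with
$\pi_L(j+1)-\pi_L(j)=d_{L,j}$.
\end{theorem}

\begin{proof}
Step 1. We prove the assertion in $\FF_p$ for a fixed reduction. Take $\theta$ from
Proposition \ref{pro3.5}(a), fix $L$, and write $d_j=d_{L,j}$. Note that $n=n'$ and
$|W|=|W'|$. Computing the dimension of $F(S_r)=S'_{\sigma r+a}$ by Proposition
\ref{pro3.4}(2) and by Lemma \ref{lem4.1}, we find
$$|I'_{\sigma r+a}|=\sum_{j\in I_r}d_j .$$
Put $i''_r=i'_{r+a}$ if $\sigma=1$, and $i''_r=1-i'_{a+1-r}$ if $\sigma=-1$. In both
cases
$$i''_{r+1}-i''_r=\sum_{j\in I_r}d_j,\qquad i''_{r+m}=i''_r+mp,$$
and $i''_0,\dots,i''_{m-1}$ are distinct modulo $m$. By \eqref{E3.4.2}, the element
$\mu''_{i''_r}\in\FF_p$ does not depend on $r$.

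Define $\pi:\ZZ\to\mathbb Q$ by $\pi(i_0)=i''_0$ and $\pi(j+1)-\pi(j)=d_j$. Then
$\pi(i_r)=i''_r$ for all $r$. Since $d_j$ has period $m$, the equality
$\pi(i_m)-\pi(i_0)=mp$ gives $d_0+\dots+d_{m-1}=m$. Therefore
$$\pi(i_r+lm)=i''_r+lm\qquad(0\leq r<m,\ l\in\ZZ),$$
and $\pi$ is an affine permutation. For $j=i_r+lm$ we have $\mu_j=lm$ and
$\mu''_{\pi(j)}=\mu''_{i''_r}+lm$ in $\FF_p$. Hence
\begin{equation}\label{E4.2.1}\tag{E4.2.1}
\mu''_{L,\pi(j)}-\mu''_{L,\pi(0)}-\mu_{L,j}=0\qquad(j\in\ZZ)
\end{equation}
holds in $\FF_p$. Adding a multiple of $m$ to $\pi$ does not affect this, so we may
assume that $0\leq\pi(0)<m$.

Step 2. The numbers $d_{L,j}$ do not depend on the reduction. So there are only
finitely many tuples $(\theta,(\pi_L)_L)$ in which $\theta$ is symplectic and $\pi_L$
is an affine permutation with increments $d_{L,j}$ and $0\leq\pi_L(0)<m_L$. Suppose
that none of them satisfies all the equations \eqref{E4.2.1} over $\CC$. For each
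tuple choose a nonzero left-hand side, and adjoin the inverses of these finitely
many elements to $R$. A reduction over the enlarged ring contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.2}]
Sufficiency was noted after Definition \ref{def1.1}. If the algebras are
isomorphic, apply Theorem \ref{thm4.2} with $d=\dim$. Then all $d_{L,j}$ equal $1$,
so each $\pi_L$ is a translation. Lemma \ref{lem1.3}(1) provides $\eta$.
\end{proof}

For the other two theorems we need the following known symmetry, compare
\cite{BC}.

\begin{lemma}\label{lem4.3}
If $c$ and $c'$ are spherically equivalent, then $U_c(W)\cong U_{c'}(W)$.
\end{lemma}

\begin{proof}
Let $\delta$ be the product of the $\alpha_L$ over one orbit of hyperplanes. Adding a
constant $\tau$ to all $\mu_{L,j}$ on this orbit changes the Dunkl operators by the
automorphism $\partial_y\mapsto\partial_y+\tau\,\partial_y(\delta)/\delta$ of $\cD$.
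So we may drop the normalization $\mu_0=0$, which was not used in Lemma
\ref{lem1.5}, and assume that $\{\mu_1,\dots,\mu_m\}=\{\mu'_1,\dots,\mu'_m\}$ for each
$L$. We show that the two spherical subalgebras then coincide inside
$e\cD e=D(\fh_\reg)^We$.

Let $A=H_c(W)$. By Lemma \ref{lem1.5}(2,3), an element of $e\cD e$ lies in $eAe$ if
and only if, for each $L$, it lies in the space of left $W_L$-invariants of
$\cO_LA^Le$. This space is spanned over $\cO_L^{W_L}$ by the elements
$$\partial_t^\beta\,x^aD^a\,D^{qm}e,\qquad 0\leq a<m,\quad q\geq0,$$
where $\partial_t^\beta$ is a monomial in the $\partial_{t_i}$. By \eqref{E1.5.1},
$x^aD^ae_0$ is a monic polynomial of degree $a$ in $E$ times $e_0$, and
$$D^{qm}e=\Delta^qe,\qquad\text{where}\quad
\Delta=x^{-m}\prod_{j=1}^{m}(E+\mu_j-m).$$
So the space is spanned by the $\partial_t^\beta E^a\Delta^qe$. These elements depend
only on the multiset $\{\mu_1,\dots,\mu_m\}$.
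\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.3}]
Sufficiency follows from Lemma \ref{lem4.3}. Conversely, suppose that
$U_c(W)\cong U_{c'}(W')$. The $R$-algebra $eH_Re$ is finitely generated, since its
associated graded ring is $S(V_R)^W$. So for $R$ large enough the isomorphism is
defined over $R$, and it gives $eAe\cong e'A'e'$ for every reduction.

Fix a reduction, take $\theta$ from Proposition \ref{pro3.5}(b), and fix $L$. Put
$l_r=\lceil i_r/m\rceil$. The arc $I_r$ contains $l_{r+1}-l_r$ multiples of $m$. So
Proposition \ref{pro3.4}(2) gives
$$\dim eS_r=p^{n-1}(l_{r+1}-l_r).$$
Since $\dim eS_r=\dim e'S'_{\sigma r+a}$ for all $r$, the integer $l'_{r+a}-l_r$ is
constant if $\sigma=1$, and $l'_{a+1-r}+l_r$ is constant if $\sigma=-1$.

Write $i_r=j+(l_r-1)m$ with $1\leq j\leq m$. Then $\mu_j=m-ml_r$ in $\FF_p$, and $j$
runs through $1,\dots,m$ as $r$ runs through $m$ consecutive integers. The same
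holds for $A'$. Thus $\{\mu'_1,\dots,\mu'_m\}$ is a translate of
$\{\sigma\mu_1,\dots,\sigma\mu_m\}$ in $\FF_p$. By \eqref{E3.4.2},
$\{\mu''_1,\dots,\mu''_m\}$ is a translate of $\{\mu_1,\dots,\mu_m\}$. In other words,
\eqref{E4.2.1} holds in $\FF_p$ for an affine permutation preserving
$\{1,\dots,m\}$.

There are finitely many such permutations and finitely many $\theta$. As in Step 2
of the proof of Theorem \ref{thm4.2}, one choice satisfies \eqref{E4.2.1} over $\CC$
for all $L$. Now apply Lemma \ref{lem1.3}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.4}]
The first assertion follows from Theorem \ref{thm4.2} and Lemma \ref{lem1.3}(3).
For the converse we may assume that $W=W'$ and that $c'$ is Hecke equivalent to the
regular parameter $c$. The group of affine permutations is generated by
$j\mapsto j+1$ and by the elements preserving $\{1,\dots,m\}$. Apply one generator on
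one orbit of hyperplanes at a time. This joins $c$ to $c'$ by a chain of parameters,
all Hecke equivalent to $c$.

By Lemmas \ref{lem1.3} and \ref{lem4.3}, consecutive members of the chain have
isomorphic Cherednik algebras or isomorphic spherical subalgebras. Every Cherednik
algebra in the chain is simple, and hence Morita equivalent to its spherical
subalgebra.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor0.5}]
Here $V\cong\fh\oplus\fh$, so an automorphism of $W$ is symplectic exactly when it
preserves the character of $\fh$. All $m_L$ equal $2$. Combine the three theorems
with Lemma \ref{lem1.3}.
\end{proof}

\section{Examples, remarks and questions}\label{sec5}

\begin{example}\label{ex5.1}
Let $W=S_n$ with $n\geq2$, so that $c$ is a single complex number. For all $c$ and
$c'$,
$$H_c\cong H_{c'}\iff c'=\pm c,\qquad\qquad U_c\cong U_{c'}\iff c'\in\{c,-1-c\}.$$
A Morita equivalence between $H_c$ and $H_{c'}$ forces $c'\in\pm c+\ZZ$. This
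condition is also sufficient, except possibly when $c$ is a rational number whose
reduced denominator lies between $2$ and $n$. For transcendental $c$ these are the
results of \cite{BEG2}.
\end{example}

\begin{example}\label{ex5.2}
Let $W$ be of type $B_2$ and write $c=(c_1,c_2)$. Rotation through $\pi/4$ normalizes
$W$ and exchanges the two classes of reflections. So $H_{c'}\cong H_c$ exactly when
$c'$ is one of $(\pm c_1,\pm c_2)$ and $(\pm c_2,\pm c_1)$.
\end{example}

\begin{remark}\label{rem5.3}
Theorem \ref{thm0.2} has a consequence for cancellation. Let $\mathbb{A}_r$ be the
$r$th Weyl algebra. If
$H_c(W)\otimes\mathbb{A}_r\cong H_{c'}(W')\otimes\mathbb{A}_r$, then
$H_c(W)\cong H_{c'}(W')$. Indeed, tensoring with $\mathbb{A}_r$ adds a trivial summand
$\CC^r$ to $\fh$, and this changes neither the parameters nor the set of symplectic
isomorphisms.
\end{remark}

Our argument uses only general points of the non-Azumaya locus. We expect that the
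deeper strata are needed to finish the Morita classification at non-regular
parameters.

\begin{question}\label{que5.4}
Are $H_{1/3}(S_3)$ and $H_{2/3}(S_3)$ Morita equivalent?
\end{question}

\begin{question}\label{que5.5}
\begin{enumerate}
\item Does the first assertion of Theorem \ref{thm0.4} hold for derived
equivalences?
\item Does Theorem \ref{thm0.2} extend to all symplectic reflection algebras?
\end{enumerate}
\end{question}

\end{document}
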